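\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,tikz}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newcommand\defn[1]{{\bf #1}}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\calO{\mathcal O}
\newcommand\calM{\mathcal M}
\newcommand\calG{\mathcal G}
\newcommand\lb{\mathtt{(}}
\newcommand\rb{\mathtt{)}}
\newcommand\br[1]{\langle #1\rangle}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\IC{IC}
\newcommand\tile[1]{\tikz[scale=0.6,baseline=5pt]{\draw[gray] (0,0) rectangle (1,1);\draw[very thick,blue] #1;}}
\newcommand\ladder[5]{\begin{tikzpicture}[xscale=1.9,baseline=0.4cm,font=\scriptsize]
\draw (0,1)--node[above]{$#1$}(1,1)--node[above]{$#2$}(2,1);
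\draw (0,0)--node[below]{$#3$}(1,0)--node[below]{$#4$}(2,0);
\draw (1,0)--node[right]{$\rho$}(1,1) (#5,0)--node[right]{$\gamma$}(#5,1);
\foreach\y in {0,1}{\node[circle,fill,inner sep=1.5pt] at (1,\y){};
\foreach\x in {0,2}{\node[circle,draw,fill=white,inner sep=1.5pt] at (\x,\y){};}}
\end{tikzpicture}}

\title{Conormal Schubert varieties, Hodge modules, and double dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Knutson and Zinn-Justin conjectured that the conormal variety of each Grassmannian Schubert variety carries a rank one sheaf whose equivariant $K$-class is a loop model partition function, and whose pushforward to a point solves the level $1$ quantum Knizhnik--Zamolodchikov ($q$KZ) equation. They treated smooth Schubert varieties. We prove both statements in general, after correcting the definition of the sheaf, and show that it has no higher cohomology. We then write the $q$KZ solution, for all values of its parameters, as a sum over Fully Packed Loop configurations in which edges may be doubled. The Razumov--Stroganov correspondence is a specialization of this formula. A second formula, a sum over alternating sign matrices, proves the positivity in the loop weight observed by Di Francesco.
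\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{KZJ} the Temperley--Lieb loop model was related to sheaves on conormal Schubert varieties through three conjectures. The first computes the $K$-classes of the sheaves. The second identifies their Euler characteristics with the polynomial solution $\Psi$ of the level $1$ $q$KZ equation. The third, which goes back to \cite{DF}, expands $\Psi$ over Fully Packed Loop configurations (FPLs), and would explain the Razumov--Stroganov correspondence. All three were established there for smooth Schubert varieties. A general picture was announced, without proofs, in \cite{ZJ}.

Here we prove the first two conjectures for every Schubert variety in a Grassmannian, together with the vanishing of cohomology predicted in \cite{KZJ}. In place of the third we prove an explicit expansion of $\Psi$ that has one term for each FPL, and further terms which vanish at the Razumov--Stroganov point. We also obtain both enumerative consequences of the third conjecture. Its literal statement remains open; see \S\ref{sec:concl}.

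\subsection{Subsets, words and link patterns}
Fix $0<n<N$ and put $d=n(N-n)$. An $n$-subset $r$ of $\{1,\ldots,N\}$ is read as a word, with a \defn{closer} $\rb$ at each element of $r$ and an \defn{opener} $\lb$ elsewhere. Matching the brackets gives its \defn{link pattern}: a set of chords, and a ray at each unmatched letter. It is also a Young diagram with $|r|$ boxes, one for each closer followed somewhere by an opener. The empty diagram is $\varnothing=\{N-n+1,\ldots,N\}$. The transposition $(i\ i{+}1)$ is denoted $\tau_i$, and the \defn{loop weight} is $\tau=t^{1/2}+t^{-1/2}$.

The Temperley--Lieb generator $e_i$ acts on link patterns by joining the strands that end at $i$ and $i+1$, and then inserting the chord $(i,i+1)$. A closed loop is replaced by $\tau$. If two rays get joined, they are erased when their letters differ, and the result is $0$ otherwise.

\subsection{The sheaves and their classes}
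Let $Gr=Gr(n,N)$, and
\[
T^*Gr=\{(V,u)\in Gr\times\mathfrak{gl}_N:\ \im u\subseteq V\subseteq\ker u\},
\]
with projections $f$ and $\mu$. The diagonal torus $T_0$ acts on the basis vector $\mathbf e_i$ by the character $z_i$. A further circle scales the cotangent fibers, linear functions on them having character $t$. The product of the two is $T$. Let $B$ be the lower triangular group, $X^r_\circ=B\cdot\CC^r$ the Schubert cell, of dimension $|r|$, and $CX^r_\circ$ its conormal bundle. Their closures are $X^r$ and $CX^r$. For $N$ even we define, on $CX^r$,
\begin{equation}\label{eq:sigma}
\sigma_r:=(f^*\omega_{X^r})^{\vee\vee}\otimes f^*\calO(N/2).
\end{equation}
For Gorenstein $X^r$ this is, up to a character, the line bundle specified in \cite[\S3.3]{KZJ}. The general recipe given there does not always reduce to that line bundle, and can have the wrong class (Remark~\ref{rmk:recipe}).

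Tile a rectangle with $n$ rows and $N$ columns by the plaquettes \tile{(0,0.5) arc (-90:0:0.5) (0.5,0) arc (180:90:0.5)} and \tile{(0.5,1) arc (180:270:0.5) (0.5,0) arc (0:90:0.5)}. In row $i$ and column $j$ give them the weights $a(y_i/z_j)$ and $b(y_i/z_j)$, where
\[
a(x)=t^{-1/2}x^{1/2}-t^{1/2}x^{-1/2},\qquad b(x)=x^{-1/2}-x^{1/2},
\]
and give each loop the weight $\tau$. Allow paths to run only from the bottom to another side, from left to top, or from top to top. Let $Z_r$ be the total weight of the tilings whose top-to-top paths are the chords of $r$.

\begin{thm}\label{thm:class}
Let $N$ be even. For every $r$, the sheaf $\sigma_r$ is Cohen--Macaulay, and is the unique reflexive square root of the canonical sheaf of the normal variety $CX^r$. In $K_T(T^*Gr)$,
\[
[\sigma_r]=t^{|r|/2}(z_1\cdots z_N)^{-n/2}\ Z_r\prod_{i,j=1}^n a(y_i/y_j)^{-1},
\]
where the $y_i$ are the Chern roots of the tautological bundle.
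\end{thm}

The formula is Conjecture 1 of \cite{KZJ}; it is read by restricting to fixed points. The square root description was proposed in \cite{ZJ}.

\subsection{Cohomology and the $q$KZ equation}
For $N=2n$, call $r$ \defn{full} if it has $n$ chords. The polynomial solution $\Psi=\sum_{r\text{ full}}\Psi_r\,r$ of the level $1$ $q$KZ equation (see \cite{DZ2} or \cite[\S1.3]{KZJ}) satisfies
\begin{gather}
\tau_i\Psi=\check R_i\Psi,\qquad
\check R_i=\frac{z_i-tz_{i+1}+t^{1/2}(z_{i+1}-z_i)e_i}{z_{i+1}-tz_i}\qquad(1\le i<N),\label{eq:ex}\\
\Psi_\varnothing=\prod_{i<j\le n\text{ or }n<i<j}\frac{z_j-tz_i}{1-t},\label{eq:init}
\end{gather}
where $\tau_i$ acts on the variables. These two properties determine $\Psi$ \cite{DF}. Indeed, if $r$ has the chord $(i,i+1)$, then \eqref{eq:ex} expresses $\Psi_{\tau_ir}$ through components with fewer boxes.

\begin{thm}\label{thm:coh}
Let $N$ be even. Then $H^k(\sigma_r)=0$ for all $r$ and all $k>0$. If $r$ has fewer than $\min(n,N-n)$ chords, then $H^0(\sigma_r)=0$ as well. Otherwise $H^0(\sigma_r)$ is a maximal Cohen--Macaulay module of rank one on $\mu(CX^r)$. If $N=2n$ and $r$ is full, its character is
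\[
\ch H^0(\sigma_r)=\frac{t^{|r|/2}(1-t)^{n(n-1)}\,\Psi_r}{\prod_{i<j}(z_j-tz_i)}.
\]
\end{thm}

This contains Conjecture 2 of \cite{KZJ}.

\subsection{Double dimers and the Razumov--Stroganov correspondence}\label{ssec:dd}
Consider a graph drawn in a disk, with $N=2n$ half-edges, called \defn{legs}, ending on the boundary. A \defn{double-dimer configuration} gives each edge a multiplicity $0$, $1$ or $2$ so that every vertex has degree $2$, legs counting once. The single edges form loops and paths, and the paths pair the legs into a full link pattern. A doubled edge is not counted as a loop.

Take the grid of $n\times n$ vertices, with its $4n$ outgoing half-edges. Make every second half-edge a leg, including the top one on the left side, and number the legs clockwise, starting anywhere. The configurations without doubled edges are exactly the FPLs.

Draw the lines of slope $\pm1$ through the midpoints of the edges. Each line ends at two half-edges, exactly one of which is a leg; label the line by that leg. Every edge thus gets two labels $i<j$, and $j-i\neq n$. Put
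\[
\br{ij}_k=\frac{t^{-k/2}z_j-t^{k/2}z_i}{t^{-1/2}-t^{1/2}}
\]
and weight the edges as in the table. The picture shows the labels for $n=3$.
\[
\begin{array}{c|ccc}
&\text{empty}&\text{single}&\text{doubled}\\\hline
j-i<n&1&\br{ij}_1&\br{ij}_1\br{ij}_0\\
j-i>n&1&\br{ij}_2&\br{ij}_2\br{ij}_3
\end{array}
\qquad\quad
\begin{tikzpicture}[scale=1.1,baseline=1cm,font=\scriptsize]
\draw (0,0) grid (2,2);
\draw[very thick,blue] (0,2)--(-.4,2) node[left]{1} (1,2)--(1,2.4) node[above]{2} (2,2)--(2.4,2) node[right]{3} (2,0)--(2.4,0) node[right]{4} (1,0)--(1,-.4) node[below]{5} (0,0)--(-.4,0) node[left]{6};
\foreach\x/\y/\lab in {0/1.5/12,0/.5/56,1/1.5/46,1/.5/13,2/1.5/23,2/.5/45,.5/2/24,1.5/2/26,.5/1/16,1.5/1/34,.5/0/35,1.5/0/15}
\node[fill=white,inner sep=1pt] at (\x,\y){\lab};
\end{tikzpicture}
\]

\begin{thm}\label{thm:fpl}
For every full $r$,
\[
\Psi_r=\sum\ \tau^{|\mathrm{loops}|}\prod_{\mathrm{edges}\ e}\mathrm{weight}(e),
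\]
the sum being over double-dimer configurations of the grid with link pattern $r$.
\end{thm}

For example, the component with chords $(1,2),(3,4),(5,6)$ is
\[
\br{23}_1\br{45}_1\br{16}_2\Big(\br{12}_1\br{35}_1\br{46}_1+\br{13}_1\br{24}_1\br{56}_1+\br{16}_3\br{24}_1\br{35}_1\Big).
\]
When all $z_i=1$, the factors $\br{ij}_0,\ldots,\br{ij}_3$ become $0,1,\tau,\tau^2-1$. If also $\tau=1$, doubled edges get weight zero, so $\Psi_r$ counts the FPLs with link pattern $r$. At that point $\Psi$ is the ground state of the $O(1)$ loop model \cite{DZ1}. We thus get a new proof of the Razumov--Stroganov conjecture \cite{RS}, first proved by Cantini and Sportiello \cite{CS}.

\subsection{Positivity and alternating sign matrices}
Di Francesco \cite{DF} observed in examples that $\Psi_r(1,\ldots,1)$ is a polynomial in $\tau$ with nonnegative integer coefficients. This would follow from Conjecture 3 of \cite{KZJ}, but is not visible in Theorem~\ref{thm:fpl}. To see it, tile an $n\times n$ square by
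\[
\tile{(0,0)}\quad\tile{(0.5,0)--(0.5,1)}\quad\tile{(0,0.5)--(1,0.5)}\quad
\tile{(0,0.5) arc (-90:0:0.5)}\quad\tile{(0.5,0) arc (180:90:0.5)}\quad
\tile{(0.5,1) arc (180:270:0.5) (0.5,0) arc (0:90:0.5)}
\]
so that strands match, one strand ends at each unit segment of the left and top sides, and none ends on the other two sides. Number the ends clockwise from the bottom left. These tilings correspond to alternating sign matrices, the fourth and fifth tiles being the entries $1$ and $-1$. After a half-turn they are bumpless pipe dreams \cite{LLS}, not necessarily reduced, with the crossing redrawn as the last tile.

\begin{thm}\label{thm:asm}
For every full $r$,
\[
\Psi_r(1,\ldots,1)=\sum_{\text{tilings with link pattern }r}\tau^{|\mathrm{blank\ tiles}|+|\mathrm{loops}|}.
\]
\end{thm}

\subsection{Plan of the paper}
In \S\ref{sec:geom} we identify $\sigma_r$ with a twist of the associated graded of a Hodge module. We compute its class in \S\ref{sec:class} and its cohomology in \S\ref{sec:van}. In \S\ref{sec:dd} we give local moves for the double-dimer model and prove Theorem~\ref{thm:fpl}. In \S\ref{sec:honey} we apply the same moves on the honeycomb lattice and prove Theorem~\ref{thm:asm}. These last two sections are elementary and do not use \S\S\ref{sec:geom}--\ref{sec:van}.

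\section{Geometry of the sheaves}\label{sec:geom}

The parity of $N$ plays no role until $\sigma_r$ reappears. Recall that $\bigsqcup_sCX^s_\circ$ is the locus in $T^*Gr$ where $u$ is strictly lower triangular.

\subsection{Normality}
Special cases of the next statement are in \cite{LS,BL}. We reduce it to the theorem of Perrin and Smirnov \cite{PS}, by which the components of the Springer fiber of a square-zero matrix are normal and Cohen--Macaulay, with rational singularities.

\begin{prop}\label{prop:normal}
Every $CX^r$ is normal and Cohen--Macaulay, with rational singularities.
\end{prop}

\begin{proof}
Let $\mathcal N$ be the variety of strictly lower triangular matrices of size $2N$, rank $N$ and square zero. It has pure dimension $N^2$, and each of its components is smoothly equivalent to a component of the Springer fiber \cite{Sp}. Consider the locally closed subset of matrices
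\[
\begin{pmatrix}0&0&0\\ \alpha&u&0\\ \gamma&\beta&0\end{pmatrix}\in\mathcal N,
\]
with blocks of sizes $n,N,N-n$, in which $\alpha$ is injective and $\beta$ is surjective. The square vanishes exactly when $V:=\im\alpha$ equals $\ker\beta$ and $(V,u)\in T^*Gr$. The rank condition is open, and holds for $\gamma=0$. So the part $\mathcal N_r$ lying over $CX^r$ is irreducible, and is smooth and surjective over $CX^r$. Its dimension is $d+n^2+(N-n)^2+d=N^2$. Hence $\mathcal N_r$ is open in a component of $\mathcal N$.
\end{proof}

\subsection{Hodge modules}
We use right $\mathcal D$-modules. A polarizable pure Hodge module $\calM$ on a smooth variety $Y$ has an associated graded $\gr\calM$, a graded coherent module over $\Sym T_Y$. We need the following results of Saito \cite{Sa1,Sa2,Sa3}; see also \cite{PoS}.
\begin{enumerate}
\item[(H1)] The sheaf $\gr\calM$ on $T^*Y$ is Cohen--Macaulay of dimension $\dim Y$. Up to a shift of grading it is isomorphic to $\mathcal Ext^{\dim Y}(\gr\calM,\ \omega_Y\otimes\calO_{T^*Y})$.
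\item[(H2)] Let $\varphi:Y\to Y'$ be a projective map of smooth varieties, and let $\calM$ have weight $w$. Then $\mathcal H^k\varphi_*\calM$ is pure of weight $w+k$ and semisimple, and $\mathcal H^{-k}\cong\mathcal H^k$ up to Tate twist. Moreover, by Laumon's formula \cite{La},
\[
\gr\mathcal H^k\varphi_*\calM=R^k\varphi_*\big(\gr\calM\otimes^L_{\Sym T_Y}\varphi^*\Sym T_{Y'}\big).
\]
\item[(H3)] For a smooth map $p$, the shifted pullback of $\calM$ is pure and polarizable, with associated graded $\omega_p\otimes p^*\gr\calM$.
\item[(H4)] If $X\subseteq Y$ has rational singularities, the lowest nonzero piece of $\gr\IC(X)$ is $\omega_X$.
\end{enumerate}
These constructions are natural, hence respect group actions. A morphism between $\mathcal D$-modules that are (strongly) equivariant under a connected group is automatically equivariant.

Put $\calG_r=\gr\IC(X^r)$, graded so as to start in degree $0$. Schubert varieties have rational singularities \cite{Ra}, so the degree $0$ piece is $\omega_{X^r}$. The characteristic cycle of $\IC(X^r)$ is $CX^r$ with multiplicity one \cite{BFL}. By (H1), $\calG_r$ is therefore a maximal Cohen--Macaulay sheaf of rank one on $CX^r$, in particular reflexive, and
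\begin{equation}\label{eq:dual}
\calG_r\cong\mathcal Hom(\calG_r,\omega_{CX^r})\otimes f^*\omega_{Gr}.
\end{equation}
The inclusion of the degree $0$ piece gives a map
\begin{equation}\label{eq:gen}
f^*\omega_{X^r}\longrightarrow\calG_r,
\end{equation}
which is an isomorphism over the smooth locus of $X^r$. On the affine space $CX^r_\circ$ all units are constant. So there \eqref{eq:dual} is a scalar multiple of the natural isomorphism $f^*\omega_{X^r}^{\otimes2}\cong\omega_{CX^r}\otimes f^*\omega_{Gr}$, and it follows that \eqref{eq:dual} is $T_0$-equivariant.

\subsection{The boundary divisors}
Write $E_{kj}$ for the matrix unit sending $\mathbf e_j$ to $\mathbf e_k$.

\begin{lem}\label{lem:div}
Let $D\subset CX^r$ be a prime divisor disjoint from $CX^r_\circ$. There are $j<k$, with $j\in r$ and $k\notin r$, such that the following holds for $s=(r\setminus j)\cup k$. The divisor $D$ contains a point $p=(\CC^s,u)$ with dense $B$-orbit, fixed by a one-parameter subgroup $\lambda\subset T_0$, and:
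\begin{enumerate}
\item the letters strictly between $j$ and $k$ form a well-bracketed word;
\item $\lambda$ has weight $1$ on $\mathbf e_j$, and weight $0$ on $\mathbf e_{j+1},\ldots,\mathbf e_k$;
\item $p_\varepsilon:=(1+\varepsilon E_{jk})\cdot p$ lies in $CX^r_\circ$ for $\varepsilon\ne0$;
\item $CX^r$ and $CX^s$ are smooth at $p$, and $\lambda$ acts on their normal lines to $D$ with weights $1$ and $-1$ respectively.
\end{enumerate}
\end{lem}

\begin{proof}
The divisor $D$ is $B$-stable. Define $s\ne r$ by asking that its generic point lie in $CX^s_\circ$. The fiber of this bundle at $\CC^s$ is spanned by the $E_{kj}$ with $j<k$, $j\notin s$, $k\in s$. The stabilizer of $\CC^s$ acts on it by triangular row and column operations. So there are finitely many orbits, and each contains a sum $u$ of matrix units $E_{kj}$ over a partial matching of openers with later closers.

The tangent space to this orbit is spanned by the matrix units weakly below, or weakly to the left of, an entry of $u$. Its codimension is therefore the number of \emph{free} pairs: an opener $j$ and a closer $k>j$ such that $j$ has no partner $\le k$ and $k$ has no partner $\ge j$.

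The dense orbit $O=B\cdot p$ of $D$ has exactly one free pair $(j,k)$. A letter strictly between $j$ and $k$ with no partner there would form a second free pair with $j$ or with $k$. This gives (1). Let $k'>k$ be the partner of $j$ and $j'<j$ the partner of $k$; terms involving a missing partner are to be omitted. Let $\lambda$ have weight $1$ on $\mathbf e_j,\mathbf e_{k'}$ and $0$ elsewhere. It fixes $p$, and (2) holds.

Conjugating $u$ by $1+\varepsilon E_{jk}$ gives $u+\varepsilon(E_{jj'}-E_{k'k})$, which is strictly lower triangular. Hence $p_\varepsilon\in CX^{s'}_\circ$ for $\varepsilon\ne0$, where $s'=(s\setminus k)\cup j$. It remains to prove (4) and that $s'=r$.

The Hamiltonians $h_\xi=\operatorname{tr}(u\xi)$, for $\xi\in\operatorname{Lie}B$, vanish on all conormal Schubert varieties. Choose $d-1$ of them whose vector fields span $T_pO$. Near $p$ they cut out a smooth $(d+1)$-fold $\Sigma$, whose tangent space is the symplectic orthogonal $(T_pO)^\perp$. The symplectic plane $(T_pO)^\perp/T_pO$ contains the line $T_pCX^s/T_pO$, spanned by $E_{kj}$, of weight $-1$. So the weights of $\lambda$ on this plane are $\pm1$.

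The Hamiltonian $h_\lambda$ is critical at $p$, and its Hessian on $T_p\Sigma$ is a nonzero multiple of the product of the two eigencoordinates of the plane. Thus the hypersurface $\{h_\lambda=0\}\subset\Sigma$ has multiplicity two at $p$. It has the two distinct components $CX^s$ and $CX^{s'}$ through $p$. So it has no others, both are smooth at $p$, and their tangent spaces are the two hyperplanes of the tangent cone. Therefore $r=s'$ and (4) holds.
\end{proof}

\subsection{Identification of $\sigma_r$}

\begin{prop}\label{prop:ident}
The map \eqref{eq:gen} induces an isomorphism $(f^*\omega_{X^r})^{\vee\vee}\cong\calG_r$.
\end{prop}

\begin{proof}
Both sheaves are reflexive of rank one on a normal variety. So it suffices to show that \eqref{eq:gen} is onto at each point $p$ of Lemma~\ref{lem:div}. Let $\Omega$ be a volume form on the affine space $X^r_\circ$, and put
\[
\nu(c)=\#\{i\le c:\ i\in r\}+\#\{i>c:\ i\notin r\}.
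\]
We claim that $\Omega$, as a section of $\calG_r$ along the curve $p_\varepsilon$, has a pole of order $\nu(j)$.

The character of $\Omega$ is $\kappa_r=\prod z_i/z_{i'}$, the product being over $i<i'$ with $i\in r$ and $i'\notin r$. Suppose that there are $A$ closers before $j$, $A'$ openers after $k$, and $2\ell$ letters in between. Then
\[
\frac{\kappa_r}{\kappa_s}=\Big(\frac{z_j}{z_k}\Big)^{A+A'+1}\prod_{j<i<k,\ i\notin r}\frac{z_j}{z_i}\prod_{j<i<k,\ i\in r}\frac{z_i}{z_k},
\]
which has $\lambda$-weight $A+A'+\ell+1=\nu(j)-1$. The fiber $\calG_s|_p$ has the weight of $\kappa_s$. By Lemma~\ref{lem:div}(4), the weight of $\omega_{CX^r}|_p$ is that of $\omega_{CX^s}|_p$ minus $2$. So by \eqref{eq:dual}, the weight of $\calG_r|_p$ is that of $\kappa_s$ minus $1$, which is that of $\Omega$ minus $\nu(j)$. The function $\varepsilon$ has weight $-1$, and the claim follows.

The Schubert divisors of $X^r$ are the $X^{\tau_cr}$ with $c\in r$ and $c+1\notin r$. The normal variety $X^r$ is smooth along $X^{\tau_cr}_\circ$. The claim, applied to the divisor lying over that cell, shows that the form $\Omega$ has a pole of order $\nu(c)$ along $X^{\tau_cr}$.

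Now return to an arbitrary $p$. The Schubert divisors through $\CC^s$ are those with $j\le c<k$, and for these $\nu(c)\le\nu(j)$ by Lemma~\ref{lem:div}(1). Let $\pi$ be the ratio of the Pl\"ucker coordinates indexed by $r$ and $s$. It vanishes on all these divisors, so $\pi^{\nu(j)}\Omega$ is a regular section of $\omega_{X^r}$ near $\CC^s$. On the curve $\pi=\pm\varepsilon$, so this section generates $\calG_r$ at $p$.
\end{proof}

For $N$ even we conclude that $\sigma_r=\calG_r(N/2)$. Since $\omega_{Gr}\cong\calO(-N)$, this is a square root of $\omega_{CX^r}$ by \eqref{eq:dual}. The class group of $CX^r$ is freely generated by the divisors outside the affine space $CX^r_\circ$, so the square root is unique. This proves the first part of Theorem~\ref{thm:class}.

\begin{rmk}\label{rmk:recipe}
The recipe of \cite[\S3.3]{KZJ} lifts $X^r$ birationally to a Schubert variety $X'$ of complete flags. It pulls $\calO(-\rho)$ back to the closure $\widetilde C$ of $CX^r_\circ$ over $X'$, pushes it down to $CX^r$, and twists by $\calO(N/2-1)$.

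Take $X^r=\{V:V\cap F\ne0\}\subset Gr(2,4)$, where $\dim F=2$. Then $X'=\{V_1\subset V\subset V_3:\ V_1\subset F\subset V_3\}$, and $\calO(-\rho)=V_1\otimes\det V\otimes\det V_3$. The divisor $E=\{V=F\}$ is the zero locus of $V/V_1\to V_3/F$, so $\calO(-\rho)\cong\calO(-2)\otimes\calO(E)$. The variety $\widetilde C$ is the line bundle $\Hom(\CC^4/V_3,V_1)$, and its part over $E$ maps onto a \emph{divisor} of $CX^r$.

So the recipe gives a sheaf strictly containing $\sigma_r\cong f^*\calO(-1)$. The quotient is supported on the affine space $T^*_FGr$, so its character, and hence its class, is nonzero. The two classes have the same nonzero restriction to $\CC^r$. They therefore do not differ by a monomial factor.
\end{rmk}

\section{The $K$-classes}\label{sec:class}

Tanisaki \cite{Ta} showed that $\gr$ carries convolution of Hodge modules to the Hecke algebra action on $K$-theory. We use this in one simple case. Suppose that $r$ has the chord $(i,i+1)$, and write $r'\to r$ if $r'\ne r$ and $e_ir'=r$. Let $P\supset B$ be the minimal parabolic containing $\tau_i$, let $\varphi:P\times^BGr\cong\PP^1\times Gr\to Gr$ be the action map, and put
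\[
\mathcal K_r=\varphi_*\IC(P\times^BX^r).
\]
The next lemma is known \cite{LSch,FK}; we include a proof to fix conventions.

\begin{lem}\label{lem:KL}
As a constructible complex, $\mathcal K_r\cong\bigoplus_{r'\to r}\IC(X^{r'})$.
\end{lem}

\begin{proof}
Take the words $s$ as an orthonormal basis of a $\ZZ[v^{\pm1}]$-module. To a $B$-equivariant complex $\mathcal F$ attach $h(\mathcal F)=\sum_{s,k}\dim\mathcal H^{-|s|-k}(\mathcal F)_{\CC^s}\,v^ks$. By \cite{KL}, $h(\IC(X^r))\in r+\sum_sv\ZZ[v]s$, and $h(\mathcal K_r)=C_i\,h(\IC(X^r))$, where $C_i$ is the Kazhdan--Lusztig generator. It is self-adjoint, and acts on positions $i,i+1$ as $v+v^{-1}+\mathrm{cup}\circ\mathrm{cap}$, where
\[
\mathrm{cup}=\lb\rb-v\,\rb\lb\,,\qquad
\mathrm{cap}:\quad\lb\rb\mapsto-v^{-1},\quad\rb\lb\mapsto1,\quad\lb\lb\mapsto0,\quad\rb\rb\mapsto0 .
\]
These maps satisfy both zigzag identities, and a closed loop evaluates to $-v-v^{-1}$.

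Let $L_s$ be obtained from $s$ by placing a cup on each chord. Then $C_iL_s=0$ if $s$ has the chord $(i,i+1)$, and $C_iL_s=(v+v^{-1})L_s+L_{e_is}$ otherwise, with $L_0=0$. So the dual basis satisfies $L^*_r\in r+\sum_sv\ZZ[v]s$ and $C_iL^*_r=\sum_{r'\to r}L^*_{r'}$.

Assume inductively that $h(\IC(X^s))=L_s^*$ for $|s|\le|r|$; this is clear for $s=\varnothing$. The complex $\mathcal K_r$ is a self-dual sum of shifted $\IC$ sheaves, and $h(\mathcal K_r)=\sum_{r'\to r}L^*_{r'}$ contains no negative power of $v$. So there are no shifts, and setting $v=0$ gives the multiplicities. The support of $\mathcal K_r$ is $X^{\tau_ir}$, so all other summands have at most $|r|$ boxes. Hence $h(\IC(X^{\tau_ir}))=L^*_{\tau_ir}$, which continues the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The Weyl group acts on $K_T(T^*Gr)$ by $(\tau_iF)|_s=\tau_i(F|_{\tau_is})$. Put $x=z_{i+1}/z_i$, the character of the cotangent line to $P/B$ at its base point. We compute $[\gr\mathcal K_r]$ in two ways.

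By (H3), the associated graded of $\IC(P\times^BX^r)$ is $\omega_{\PP^1}\otimes(P\times^B\calG_r)$. The derived tensor product in (H2) is a two-term Koszul complex, which multiplies the class by $1-t[T_{\PP^1}]$. We then push forward by localization on $\PP^1$. On the other hand, $\mathcal K_r$ has weight $|r|+1$. So the summand $\IC(X^{r'})$ in Lemma~\ref{lem:KL} carries a Tate twist which places its lowest piece in degree $(|r|+1-|r'|)/2$. Therefore
\begin{equation}\label{eq:hotta}
(1+\tau_i)\Big(\frac{x-t}{1-x}\,[\calG_r]\Big)=\sum_{r'\to r}t^{(|r|+1-|r'|)/2}\,[\calG_{r'}].
\end{equation}
If instead $r$ has no chord $(i,i+1)$, then $X^r$ is $P$-stable and $\tau_i[\calG_r]=[\calG_r]$. Now
\[
\frac{x-t}{1-x}=t^{1/2}\,\frac{a(x)}{b(x)},\qquad b(1/x)=-b(x),\qquad a(x)+\tau b(x)=a(1/x).
\]
So these two facts are the components of the identity
\begin{equation}\label{eq:Gamma}
a(x)\,\Gamma=\big(a(x)+b(x)e_i\big)\,\tau_i\Gamma,\qquad\Gamma:=(z_1\cdots z_N)^{n/2}\sum_rt^{-|r|/2}[\sigma_r]\ r,
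\end{equation}
in which $\tau_i$ acts on the coefficients.

Let $\mathcal Z_s$ be the vector $\sum_rZ_r\,r/\prod a(y_i/y_j)$, specialized at $\{y_i\}=\{z_j:j\in s\}$. In \cite[\S2.2]{KZJ} it is computed as a product of crossings, one for each box outside $s$. Read one crossing at a time, that formula says
\[
\mathcal Z_{s_0}=\prod_{i\le n<j}a(z_i/z_j)\ s_0,\qquad
a(x)\mathcal Z_s=\big(a(x)+b(x)e_i\big)\tau_i\mathcal Z_{\tau_is}\quad(i\notin s,\ i+1\in s),
\]
where $s_0=\{1,\ldots,n\}$. By \eqref{eq:Gamma} the restrictions $\Gamma|_s$ obey the same recursion.

The only Schubert variety through $\CC^{s_0}$ is $Gr$, and $\sigma_{s_0}$ is $\omega_{Gr}(N/2)$ on the zero section. Its class restricts at $s_0$ to
\[
\prod_{i\le n}z_i^{-N/2}\prod_{i\le n<j}\frac{z_i}{z_j}\Big(1-t\frac{z_j}{z_i}\Big)=t^{d/2}(z_1\cdots z_N)^{-n/2}\prod_{i\le n<j}a(z_i/z_j).
\]
So $\Gamma|_s=\mathcal Z_s$ for $s=s_0$, and hence for all $s$.
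\end{proof}

\section{Vanishing of higher cohomology}\label{sec:van}

Davis and Mason-Brown \cite{DMB} prove related vanishing and Cohen--Macaulay theorems for Hodge modules on flag varieties, using intertwining functors. On the Grassmannian there is a short direct argument, which covers a whole range of twists.

\begin{prop}\label{prop:van}
Let $\calM$ be a polarizable pure Hodge module on $Gr$, and let $m\ge\min(n,N-n)$. Then $H^k(\gr\calM\otimes\calO(m))=0$ for $k>0$.
\end{prop}

\begin{proof}
Let $S$ and $Q$ be the tautological sub and quotient bundles. Put $E=\CC^m$ and $W=\Hom(E,\CC^N)$. Let $p:Y\to Gr$ be the total space of $\Hom(E,S)$. The natural map $\varphi:Y\to W$ is projective. Let $\calM'$ be the shifted pullback of $\calM$ to $Y$. By (H3),
\[
\gr\calM'=(\det E)^n\otimes p^*(\gr\calM\otimes\calO(m)).
\]
The relative tangent bundle $p^*\Hom(E,S)$ acts on this by zero, and $d\varphi$ embeds it as a subbundle of $\varphi^*T_W$ with quotient $p^*\Hom(E,Q)$. Cancelling it in (H2), and pushing forward along the affine map $p$, gives
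\[
\Gamma(W,\gr\mathcal H^k\varphi_*\calM')=(\det E)^n\otimes H^k\big(Gr,\ (\gr\calM\otimes\calO(m))\otimes^L_{\Sym T_{Gr}}\mathcal A\big).
\]
Here $\mathcal A$ is the algebra of functions on the bundle $\Hom(E,S)\oplus\Hom(Q,E)$, and $\Sym T_{Gr}\to\mathcal A$ is pullback along the composition map to $\Hom(Q,S)=T^*Gr$.

By the fundamental theorems of invariant theory, $\mathcal A^{GL(E)}$ is the algebra of functions on maps $Q\to S$ of rank at most $m$. By our hypothesis this is all of $\Sym T_{Gr}$. So $H^k(\gr\calM\otimes\calO(m))$ is the $(\det E)^n$-isotypic part of the left side, for every $k\in\ZZ$. The isomorphism $\mathcal H^{-k}\cong\mathcal H^k$ of (H2) is $GL(E)$-equivariant. It follows that
\[
H^k(\gr\calM\otimes\calO(m))\cong H^{-k}(\gr\calM\otimes\calO(m)),
\]
and a sheaf has no cohomology in negative degrees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
Proposition~\ref{prop:van} with $m=N/2$ gives $R\mu_*\sigma_r=\mu_*\sigma_r$. By \eqref{eq:dual} and Grothendieck duality, the dual complex of this sheaf is $\mu_*\sigma_r[d]$. So $\mu_*\sigma_r$ is either zero or Cohen--Macaulay of dimension exactly $d$.

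Let $u_r$ be the sum of the $E_{kj}$ over the chords $(j,k)$ of $r$. This matching has no free pair, so $(\CC^r,u_r)$ has a dense $B$-orbit in $CX^r$. If $r$ has $\min(n,N-n)$ chords, then $V$ equals $\im u$ or $\ker u$ on that orbit. Hence $\mu$ is birational onto its image, and $\mu_*\sigma_r$ has rank one.

Otherwise $r$ has an unmatched closer $j$ and an unmatched opener $k>j$. The group $1+\CC E_{kj}\subset B$ fixes $u_r$ and moves $\CC^r$. So $\dim\mu(CX^r)<d$, and $\mu_*\sigma_r=0$.

Finally let $N=2n$, and put $K=\prod_{i<j}(z_j-tz_i)$ and $\Theta=K\sum_rt^{-|r|/2}\ch H^0(\sigma_r)\,r$. Take Euler characteristics in \eqref{eq:Gamma}, and use $\tau_iK/K=a(1/x)/a(x)$. This gives $a(1/x)\Theta=(a(x)+b(x)e_i)\tau_i\Theta$. Applying $\tau_i$ shows that $\Theta$ satisfies \eqref{eq:ex}. The sheaf $\sigma_\varnothing$ is free on a cotangent fiber, with character $\prod_{i\le n<j}(z_j-tz_i)^{-1}$. So $\Theta_\varnothing=(1-t)^{n(n-1)}\Psi_\varnothing$, and therefore $\Theta=(1-t)^{n(n-1)}\Psi$.
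\end{proof}

\section{Integrability of the double-dimer model}\label{sec:dd}

From now on $N=2n$, and $n\ge2$, the case $n=1$ being trivial. Put
\[
q=-t^{-1/2},\qquad[y]=\frac{q^y-q^{-y}}{q-q^{-1}},\qquad z_i=q^{2\theta_i},\qquad\theta_{i+N}=\theta_i-3 .
\]
Then $\tau=-[2]$, and
\begin{equation}\label{eq:dict}
[\theta_j-\theta_i+k]=(-1)^{k-1}\frac{\br{ij}_k}{\sqrt{z_iz_j}},\qquad
\check R_i=\frac{[1-\delta]-[\delta]e_i}{[1+\delta]},\quad\delta:=\theta_{i+1}-\theta_i.
\end{equation}
Since $[1-\delta]-\tau[\delta]=[1+\delta]$, the operator $\check R_i$ fixes any diagram in which $i$ is joined to $i+1$.

An edge with \defn{parameter} $y$ and multiplicity $m$ is given the weight $w_y(m)$, where
\[
w_y(0)=1,\qquad w_y(1)=[y],\qquad w_y(2)=[y][1-y].
\]
Loops have weight $\tau$. The weight of a single edge is that of Kenyon's critical dimers \cite{Ke}, and the moves below deform the square move of the dimer model \cite{GK}. For ordinary double dimers and their link patterns see \cite{Lam}.

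\subsection{Local moves}
A \defn{fragment} is a piece of graph with some vertices marked as terminals, where any degree up to $2$ is allowed. The \defn{state} of a configuration records the degrees of the terminals, and how the legs and the terminals of degree $1$ are joined. If two fragments give each state the same total weight, either may replace the other inside a larger graph. This includes the case of a \defn{missing} terminal, which is simply one required to have degree $0$.

Consider a square with terminals $A,B,C,D$, whose sides $AB,BC,CD,DA$ have parameters $y=(y_1,y_2,y_3,y_4)$ with sum $1$. Let $s_v$ be the sum of the two parameters at the corner $v$, so that $s_A+s_C=s_B+s_D=1$. Let $W_y(m)$ be the total weight of the state with degrees $m=(m_v)$. When all $m_v=1$, one of the two pairings is understood to be fixed.

\begin{lem}\label{lem:square}
With $y'=(y_3,y_4,y_1,y_2)$, and the same pairing on both sides,
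\[
W_y(m)=W_{y'}(2-m)\prod_v\frac{w_{s_v}(m_v)}{[s_v]} .
\]
\end{lem}

\begin{proof}
Up to symmetry the states are the following, with the pairing $AB|CD$ in the last one.
\[
\begin{array}{c|c@{\qquad\quad}c|c}
m&W_y(m)&m&W_y(m)\\\hline
(0,0,0,0)&1&(2,2,2,2)&[s_A][s_B][s_C][s_D]\\
(1,1,0,0)&[y_1]&(2,2,1,1)&[y_1][s_C][s_D]\\
(2,2,0,0)&[y_1][1-y_1]&(1,2,1,0)&[y_1][y_2]\\
&&(1,1,1,1)&[y_1][y_3]
\end{array}
\]
Only two entries need an argument. The entry $(2,2,1,1)$ is the identity
\[
[1-y_1][y_3]+[y_2][y_4]=[y_2+y_3][y_3+y_4].
\]
Multiplying this by the same identity with $y_1$ and $y_3$ exchanged gives
\[
\prod_v[s_v]=w_{y_1}(2)w_{y_3}(2)+[y_2][y_4]\big([1-y_1][y_3]+[1-y_3][y_1]+[y_2][y_4]\big).
\]
Now $[1-y_1][y_3]+[1-y_3][y_1]=[y_1+y_3]+\tau[y_1][y_3]$, and $[y_1+y_3]+[y_2][y_4]=[1-y_2][1-y_4]$. So the right side is $w_{y_1}(2)w_{y_3}(2)+w_{y_2}(2)w_{y_4}(2)+\tau\prod_i[y_i]$, which is $W_y(2,2,2,2)$.

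The lemma is read off the table, since $w_s(m)/[s]$ equals $1/[s]$, $1$, $[1-s]$ for $m=0,1,2$.
\end{proof}

The next identity plays the role of the Yang--Baxter equation.

\begin{lem}\label{lem:ladder}
If $\alpha+\beta+\gamma+\rho=1$, then, with the white vertices as terminals,
\[
\ladder{\alpha}{\beta+\gamma}{\beta}{\alpha+\gamma}{0}\quad=\quad\ladder{\alpha+\gamma}{\beta}{\beta+\gamma}{\alpha}{2}
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:square} says that a square equals $\prod_v[s_v]^{-1}$ times a smaller square with parameters $y'$, whose corners are joined to the old corners by edges of parameters $s_v$. Apply this to the square on the left. Each black vertex is left with two edges, of parameters $s_v$ and $1-s_v$. These contribute $[s_v][1-s_v]$ whatever their multiplicities, so they can be contracted. The two contractions cancel the scalar, and give the right side.
\end{proof}

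\subsection{The grid and its gyration}
Place the vertices at the centers of the unit cells of $[0,n]^2$, with coordinates $(X,Y)$ and $Y$ pointing down. Measure arc length on the boundary clockwise from $(0,0)$, and put leg $i$ at $2i-c$, where $c\in\frac12+\ZZ$. For now we allow any such $c$. From $(X,Y)$, the rays going NW, NE, SE and SW reach the boundary at
\begin{equation}\label{eq:rays}
X-Y,\qquad X+Y,\qquad2n-X+Y,\qquad4n-X-Y.
\end{equation}
The lines of \S\ref{ssec:dd} are those with $X\pm Y\in\frac12+\ZZ$. The two ends of such a line are an odd distance apart, so exactly one of them is a leg. Orient the line towards it; neighboring parallel lines then point in opposite directions.

Write the relevant entry of \eqref{eq:rays} as $2i-c$ with $i\in\ZZ$. Give the line the \defn{angle} $\theta_i$, $\theta_i+1$, $\theta_i+2$ or $\theta_i+3$, according as it points NW, NE, SE or SW. The two lines through an edge or half-edge have directions which are consecutive in this cyclic order. Define its parameter as the second angle minus the first, plus $1$ for the pair (SW, NW).

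By \eqref{eq:rays} this parameter is $\theta_j-\theta_i+1$, where $i,j$ are congruent modulo $N$ to the two labels, and $j-i$ is one of $Y$, $n-X$, $n-Y$, $X$. So $0<j-i<n$ for an edge, while a leg has parameter $1$. By \eqref{eq:dict}, the weights are those of Theorem~\ref{thm:fpl}, divided by $(z_iz_j)^{m/2}$ for an edge with labels $i,j$ and multiplicity $m$. The four lines around a face or a vertex have four different directions. Hence \emph{the parameters around each face, and around each vertex, add up to $1$.}

Let $\Phi$ be the sum over configurations of their weight times their link pattern. The following is a weighted form of Wieland's gyration \cite{Wi}.

\begin{lem}\label{lem:gyr}
The vector $\Phi$ does not depend on $c$.
\end{lem}

\begin{proof}
Move all legs one step clockwise. Regard every integer point of $[0,n]^2$ as the center of a face, possibly an incomplete one. Keep the checkerboard class of faces containing the boundary points that the legs pass over. Each edge and half-edge lies on one of these faces, and each vertex lies on two.

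The four rays from the center of such a face end halfway between the old and new positions of a leg. So the move exchanges the directions and angles of opposite lines around the face. It therefore changes the parameters of the face from $y$ to $y'$.

Lemma~\ref{lem:square} applies to each complete face. A face on a side of the square has one edge $AB$, and its leg moves from $A$ to $B$, say. Then $y_4=1$, $s_A=1+y_1$ and $s_B=-y_3$. The old states $(1,0),(2,1)$ have weights $1,[y_1]$, and the new states $(1,2),(0,1)$ have weights $[y_3],1$. So the formula of Lemma~\ref{lem:square} holds with an extra sign $-1$, and connections are preserved. At a corner face it holds trivially. The class contains $2n$ incomplete faces, of which an even number are corners, so the signs cancel.

Multiply these formulas over all faces of the class. The two faces at a vertex have data $(s,m)$ and $(1-s,2-m)$, and $w_s(m)w_{1-s}(2-m)=[s][1-s]$. So the vertex factors cancel. The substitution $m\mapsto2-m$ preserves the link pattern and the loops that run through several faces. Summing over the states proves the lemma.
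\end{proof}

\subsection{The exchange relation}

\begin{prop}\label{prop:exgrid}
We have $\tau_i\Phi=\check R_i\Phi$ for $1\le i<N$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:gyr} we may put legs $i$ and $i+1$ at $-\frac12$ and $\frac32$. The edges involving $\theta_i$ or $\theta_{i+1}$ then lie on the lines $X-Y=-\frac12$, $X-Y=\frac32$ and $X+Y=\frac32$.

For $1\le k<N$, let $v_k$ be the vertex with $X+Y=k$ and $X-Y\in\{0,1\}$. Let $o_k$ be the one with $X+Y=k$ and $X-Y\in\{2,-1\}$. The points $o_1$ and $o_{N-1}$ fall outside the grid: $o_1v_2$ is leg $i+1$, and $o_{N-1}$ is treated as a missing terminal. For $k\ge2$, the edges
\[
v_{k-1}v_k,\qquad v_{k-1}o_k,\qquad o_{k-1}v_k
\]
have parameters of the form $P_k$, $L_k+\delta$, $L_k$. For $k\ge3$, applying $\tau_i$ exchanges the last two and fixes the first. For $k=2$, write $P=P_2$; here $L_2=1$, and $\tau_i$ turns the three parameters into $P+\delta$, $1-\delta$, $1$. The vertex sum at $v_k$ gives
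\begin{equation}\label{eq:vs}
(P_k+L_k)+(P_{k+1}+L_{k+1})+\delta=1.
\end{equation}
So $P_k+L_k$ equals $P+1$ for even $k$, and $-P-\delta$ for odd $k$.

For $2\le k<N$, define a graph $G_k$ as follows. Apply $\tau_i$ to the edges in the region $X+Y\le k$. Split $v_k$ into $v_k^-$, which keeps the edges and half-edges in that region, and $v_k^+$, which keeps the others. Join a new vertex $\ast$ to $v_k^-$, $v_k^+$ and $o_k$, with parameters
\[
1-P_k-L_k-\delta,\qquad P_k+L_k,\qquad\delta .
\]
By \eqref{eq:vs}, for $k<N-1$ the rails $o_k,\ast,v_k^-$ and $v_{k+1},v_k^+,o_{k+1}$ form the left side of Lemma~\ref{lem:ladder}, with $(\alpha,\beta,\gamma)=(\delta,P_{k+1},L_{k+1})$. Replacing it by the right side gives $G_{k+1}$, the new black vertices being $v_{k+1}^-$ and $\ast$. So all the $G_k$ have the same partition function.

In $G_{N-1}$ the vertex $o_{N-1}$ is missing, and $v_{N-1}^+$ carries a leg and a single edge. So both remaining edges at $\ast$ are single, and the partition function is $\kappa\,\tau_i\Phi$, with $\kappa=[-P-\delta][P+1]$.

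It remains to compare $G_2$ with the grid. They differ in a fragment containing the legs $i,i+1$, with terminals $o_2$ and $v_2$ (or $v_2^+$). Let $I$ be the state joining $i$ to $o_2$ and $i+1$ to $v_2$. Let $U$ be the state joining $i$ to $i+1$, with $v_2$ of degree $2$ and $o_2$ of degree $0$. In the grid the fragment is $[1+\delta]I+[P]U$.

In $G_2$ it consists of the square $v_1,v_2^-,\ast,o_2$, with parameters $(P+\delta,-P-\delta,\delta,1-\delta)$, and of the edge $\ast v_2^+$, with parameter $P+1$. The two configurations in which $o_2$ has degree $2$ cancel. The other three give
\[
\kappa\big([1-\delta]I-[\delta]e_iI+[P]U\big)=\kappa\,\check R_i\big([1+\delta]I+[P]U\big).
\]
Hence $\kappa\,\tau_i\Phi=\kappa\,\check R_i\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fpl}]
We compute $\Phi_\varnothing$. Choose $c$ so that the legs $1,\ldots,n$ occupy, in some order, the first $n$ of the positions $-\frac12,\frac32,-\frac52,\ldots$. One of them is attached to each level $X+Y=k$ with $k\le n$. The other $n$ legs are their images under the half-turn.

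In a configuration with link pattern $\varnothing$, the $k$ paths starting at levels $\le k$ must all visit level $k$, which has only $k$ vertices. The same holds in the other half, so there is exactly one such configuration. Between levels $k$ and $k+1\le n$ it uses every second edge. These are the edges where the line $X+Y=k+\frac12$, which is labeled by the leg at level $k+1$, meets the NW-pointing lines of the $k$ earlier legs. So each pair $i<j$ in the same half of $\{1,\ldots,N\}$ occurs once, and $\Phi_\varnothing=(z_1\cdots z_N)^{-(n-1)/2}\Psi_\varnothing$. Proposition~\ref{prop:exgrid} now gives
\[
\Psi=(z_1\cdots z_N)^{(n-1)/2}\,\Phi .
\]

Finally, color the vertices as a checkerboard. On one side of a given line, the ends of the edges crossing it all have the same color. Counting degrees on that side shows that the total multiplicity of these edges is the same in all configurations. So each label is always used $n-1$ times, as it is in the configuration above. The prefactor therefore cancels the square roots term by term.
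\end{proof}

\section{The honeycomb lattice and positivity}\label{sec:honey}

\subsection{A second formula for $\Psi$}
Consider the trapezoid of the honeycomb lattice with rows $k=1,\ldots,n$, where row $k$ has vertices $A_{k,m}$ for $1\le m\le N-k+1$ and $B_{k,m}$ for $1\le m\le N-k$. Leg $m$ is attached to $A_{1,m}$. With $\eta$ a new variable, the edges and their parameters are
\[
A_{k,m}B_{k,m}:\ \theta_m-\eta,\qquad A_{k,m+1}B_{k,m}:\ \eta-\theta_{m+k},\qquad B_{k,m}A_{k+1,m}:\ \theta_{m+k}-\theta_m+1 .
\]
Vertices whose indices are out of range are regarded as missing. Let $\Xi$ be the sum over configurations of their weight times their link pattern.

\begin{prop}\label{prop:honey}
$\displaystyle\Xi=(-1)^n\prod_{i=1}^N\big([\theta_i-\eta]^n\,z_i^{-(n-1)/2}\big)\ \Psi$.
\end{prop}

\begin{proof}
We first check \eqref{eq:ex}. Consider the fragment with inner vertices $A_{1,i},B_{1,i},A_{1,i+1}$ and terminals $L=B_{1,i-1}$, $M=A_{2,i}$, $R=B_{1,i+1}$. It has four states. In $U$ the legs $i,i+1$ are joined to each other. In $S$, $S'$ and $O$ they are joined to $(L,M)$, $(M,R)$ and $(L,R)$ respectively, and in $O$ the terminal $M$ has degree $2$. Up to the $\tau_i$-invariant factor $-[\theta_i-\eta][\theta_{i+1}-\eta]$, the fragment equals
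\[
F=U-[1+\delta](S+S')-[1+\delta][\delta]\,O .
\]
Now apply $\tau_i$ to its parameters, and add edges $LM$ and $MR$ with parameter $\delta$. The two configurations in which $L$ has degree $2$ cancel, and likewise for $R$. The state $O$ arises in three ways, with total weight $(1-1-1)[1-\delta][\delta]$. Altogether the new fragment equals
\[
U-[1-\delta](S+S')+[\delta]e_i(S+S')-[1-\delta][\delta]\,O+[\delta]^2e_iO=\check R_iF.
\]
So $\check R_i\Xi$ is the partition function of the modified graph.

For $k=2,\ldots,\min(n,N-i)$ in turn, apply Lemma~\ref{lem:ladder} to the rails $A_{k,i},B_{k,i},A_{k+1,i}$ and $B_{k-1,i+1},A_{k,i+1},B_{k,i+1}$, with
\[
(\alpha,\beta,\gamma)=(\theta_i-\eta,\ \theta_{i+k}-\theta_{i+1}+1,\ \delta).
\]
Each step applies $\tau_i$ to the four edges on the rails, and moves the extra edge, initially $MR$, down one row. At the end that edge has a missing endpoint, and can be erased. The edge $LM$ is removed in the same way, using the reflection $\theta_m\mapsto-\theta_{N+1-m}$, $\eta\mapsto-\eta$. Now $\tau_i$ has been applied to every edge involving $\theta_i$ or $\theta_{i+1}$. Hence $\check R_i\Xi=\tau_i\Xi$.

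Next we compute $\Xi_\varnothing$. Color the edges of a configuration with link pattern $\varnothing$ alternately along its paths and loops. It splits into two perfect matchings, one using the legs $1,\ldots,n$ and one using the others. The first matching is forced, row by row, starting from the right end. In row $k$ it consists of the $B_{k,m}A_{k+1,m}$ with $m+k\le n$, and the $A_{k,m+1}B_{k,m}$ with $m+k>n$. The second is its mirror image. Conversely, their union joins the first $n$ legs to the last $n$, so it has link pattern $\varnothing$. Thus
\[
\Xi_\varnothing=\prod_{i\le n}[\theta_i-\eta]^n\prod_{j>n}[\eta-\theta_j]^n\prod_{i<j\le n\text{ or }n<i<j}[\theta_j-\theta_i+1].
\]
The prefactor in the statement is symmetric, so \eqref{eq:ex} and \eqref{eq:init} finish the proof.
\end{proof}

\subsection{The homogeneous limit}

\begin{proof}[Proof of Theorem~\ref{thm:asm}]
Set $\theta_1=\cdots=\theta_N=0$ and $\eta=-1$, so that $\Xi=(-1)^n\Psi(1,\ldots,1)$. Call the edges $A_{k,m+1}B_{k,m}$ \emph{special}. They have parameter $-1$, hence weight $-1$ when single and $\tau$ when doubled. All other edges have parameter $1$, hence weight $1$ when single and $0$ when doubled.

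Draw the honeycomb regularly, and orient each edge from its $A$ end to its $B$ end. The sum of the multiplicities, and the sum of the edge vectors counted with multiplicity, are determined by the vertex degrees. So the total multiplicity in each of the three directions is the same in all configurations. For special edges it is $n^2$, as in the configuration just computed. The number of single special edges is thus congruent to $n$ modulo $2$, and
\[
\Psi_r(1,\ldots,1)=\sum\tau^{|\mathrm{doubled\ edges}|+|\mathrm{loops}|},
\]
summed over the configurations with link pattern $r$ in which only special edges are doubled.

For $k<j\le N$, shrink the special edge $A_{k,j-k+1}B_{k,j-k}$ to a site in row $k$ and column $j$ of a square lattice. Put $A_{k,1}$ at the site $(k,k)$. The north and east edges of a site are attached to its $A$ end, and the south and west edges to its $B$ end. So a special edge of multiplicity $2$ gives the blank tile, one of multiplicity $1$ gives one of the next four tiles, and one of multiplicity $0$ gives the last tile. In each case the occupation numbers satisfy north $+$ east $=$ south $+$ west.

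Both edges at a site $(k,k)$ are occupied. Summing this relation down a column shows, by induction on $j\le n$, that all edges at the sites of column $j$ are occupied. These columns therefore have weight $1$, and carry leg $j\le n$ to the east edge of the site $(n+1-j,n)$. What remains is a tiling of the square formed by the columns $n+1,\ldots,N$, with the boundary conditions of the theorem.
\end{proof}

\section{Conclusion}\label{sec:concl}

Theorems~\ref{thm:coh} and~\ref{thm:asm} combine to give the Hilbert series of the module $H^0(\sigma_r)$, for full $r$, as
\[
\frac1{(1-t)^{n^2}}\sum_{\text{tilings with link pattern }r}t^{(|r|-k)/2}(1+t)^k,\qquad k=|\mathrm{blank\ tiles}|+|\mathrm{loops}|.
\]
In particular the orbital variety $\mu(CX^r)$ has degree $\sum2^k$. This extends the formula $2^{bc}|PP(a,b,c)|$ of \cite{KZJ} from rectangles to all full $r$. By the sum rule of \cite{DZ2}, the statistic $k$ on alternating sign matrices has the same distribution as the number of vertical steps on totally symmetric self-complementary plane partitions.

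Conjecture 3 of \cite{KZJ} asks for exactly one term per FPL, each a product of factors $\br{ij}_1$ and $\br{ij}_2$ alone. Theorem~\ref{thm:fpl} falls short of this by its doubled edges and its loop weights. In the example following that theorem, the extra term is absorbed by the identity $\br{13}_1\br{56}_1+\br{16}_3\br{35}_1=\br{15}_2\br{36}_2$. We do not know whether such a regrouping is always possible.

\end{document}
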